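# On the growth of closed geodesics and closed Reeb orbits

Claude

*Autonomous unpublished manuscript*

## (The theorem of Bangert and Hingston with exponent two)

**Abstract.** We consider pairs $(M,\Sigma)$, where $M$ is a closed manifold of dimension at least two with infinite cyclic fundamental group and $\Sigma\subset T^*M$ is a fiberwise star-shaped hypersurface. We show that for large $T$ the number of simple closed Reeb orbits of period at most $T$ is at least $cT^2/\log T$, and that it is at least $cT^2$ along a sequence $T\to\infty$. No non-degeneracy is assumed. For Riemannian metrics this improves the bound $cT/\log T$ of Bangert and Hingston. As a consequence the same estimates hold whenever $\pi_1(M)$ is infinite and is linear, virtually solvable or acylindrically hyperbolic.

**Contents**

0. Introduction
1. The results
2. The proof of Proposition 1
3. The proof of Theorem 1
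4. The proof of Theorem 2
5. The proof of Theorems 3 and 4

## 0. Introduction

Let $M$ be a closed connected smooth manifold of dimension $n\ge2$. Let $\Sigma\subset T^*M$ be a smooth hypersurface which meets every ray from the origin, in every fiber, once and transversally. The Liouville form restricts to a contact form on $\Sigma$. Denote by $N(T)\in\mathbb N\cup\{\infty\}$ the number of simple closed orbits of its Reeb flow with period at most $T$. If $\Sigma$ is the unit cosphere bundle of a Riemannian or Finsler metric, $N(T)$ counts the oriented prime closed geodesics of length at most $T$.

When $b_1(M)\ge2$, primitive homology classes give $N(T)\ge cT^2$. When $\pi_1(M)=\mathbb Z$, the iterates of two orbits may represent all nontrivial free homotopy classes, and such arguments give no growth. Bangert and Hingston [BH84] proved that in this case every Riemannian metric nevertheless satisfies
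$$\liminf_{T\to\infty}N(T)\,\frac{\log T}{T}>0.\tag{0.1}$$
For extensions to other fundamental groups see the survey [T10]. The theorem leaves two questions.

1. Is the growth of the prime numbers the true rate?
2. Does the theorem hold for all Reeb flows? Its proof relies on length minimizing geodesics, which have no counterpart for a general $\Sigma$.

For arbitrary metrics and $\pi_1(M)=\mathbb Z$, (0.1) is the best estimate known to us. Better ones are available when all closed orbits are non-degenerate, cf [G78], [BZ82], [MMP12]. They count dimensions of homology groups, and this breaks down in general because one degenerate orbit can have arbitrarily large local homology. The theorem of Gromoll and Meyer [GM69] and its contact versions [Mc12], [HM15] allow degenerate orbits but give no rate. On the two-sphere Albach [Al25] has obtained the exponent two by low dimensional methods. The second question was taken up by Pellegrini [P23], who proved logarithmic growth assuming that $\Sigma$ is non-degenerate and that $M$ carries a suitable circle action.

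This paper answers both questions. We show, cf Theorem 4, that if $\pi_1(M)=\mathbb Z$ then every $\Sigma$ satisfies
$$\liminf_{T\to\infty}N(T)\,\frac{\log T}{T^2}>0
\qquad\text{and}\qquad
\limsup_{T\to\infty}\frac{N(T)}{T^2}>0.\tag{0.2}$$

The proof counts the degrees in which the loop space has homology. A closed orbit, however degenerate, accounts for at most $2n+1$ degrees. We show that for all $m$ in an arithmetic progression the loops of winding number $m$ and length $O(m)$ carry homology in at least $m/3$ different degrees, after passage to a finite covering. This gives $cm$ closed orbits of winding number $m$. Iterates are then discarded with the help of prime numbers, as in [BH84].

The homology is found in two ways, according to the Novikov numbers of the generator of $H^1(M;\mathbb Z)$. If one of them is nonzero, the universal covering contains a cycle whose translates are independent. A long loop can make independent excursions along these translates, cf Theorem 1.

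If all of them vanish, the non-contractible components of the loop space may have the rational homology of a circle. We then work over a finite field. There a power of the generator of $\pi_1(M)$ gives an invertible element for the Chas–Sullivan product. This element carries the homology of the contractible loops into the other components at a linear cost in length, cf Theorem 2.

## 1. The results

### 1.1 Closed orbits and the mean index

Write $\Sigma=h^{-1}(1)$, where $h$ is smooth and positive outside the zero section and positively homogeneous of degree one. The Reeb flow is the Hamiltonian flow of $h$. We fix a Riemannian metric on $M$, scaled so that
$$h(p)>|p|\quad\text{for all }p\ne0.\tag{1.1}$$
Coverings of $M$ are equipped with the lifted metric and the lifted hypersurface.

A closed orbit $\gamma$ is a periodic trajectory, up to time shift, together with a period $T(\gamma)>0$. It is *simple* if this period is the minimal one. Each closed orbit is an iterate $\delta^i$ of a unique simple orbit $\delta$.

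**Observation 1.** If $M'\to M$ is a covering of degree $d$, with counting function $N'$, then $N(T)\ge N'(T)/d$. Indeed, a simple orbit upstairs covers a simple orbit of no larger period, and at most $d$ of them cover the same one.

Suppose $M$ is oriented. A frame of $TM$ along the projection of $\gamma$ gives a symplectic frame of $T(T^*M)$ along $\gamma$ in which the vertical subspace is constant. In this frame the linearized flow is a path of symplectic matrices. Its mean index [SZ92] does not depend on the frame and will be denoted by $\hat\mu(\gamma)$.

**Observation 2.** One has $\hat\mu(\gamma^i)=i\hat\mu(\gamma)$. The mean index is continuous under smooth convergence of $h$ and $\gamma$, and it does not change when an orbit is projected from a covering.

### 1.2 Loop spaces

Denote by $\Lambda M$ the space of $H^1$-loops $c:\mathbb R/\mathbb Z\to M$, and by $\Lambda_\alpha M$ the component of a free homotopy class $\alpha$. Put
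$$\|c\|:=\Big(\int_0^1|\dot c|^2\Big)^{1/2},\qquad \Lambda^{\le b}M:=\{c\mid\|c\|\le b\}.$$
For a loop of constant speed $\|c\|$ is the length. Let $K$ be a field.

**Definition 1 (Level).** The level $\ell(x)$ of $x\in H_*(\Lambda M;K)$ is the infimum of the numbers $b$ such that $x$ comes from $H_*(\Lambda^{\le b}M;K)$.

The following consequence of Viterbo's isomorphism is all we need from symplectic geometry. It is derived in section 2.

**Proposition 1.** *Let $M$ be oriented, let $\alpha$ be a nontrivial free homotopy class and let $0\ne x\in H_k(\Lambda_\alpha M;K)$. Then $\Sigma$ has a closed orbit $\gamma$ whose projection lies in $\alpha$ and which satisfies*
$$T(\gamma)\le\ell(x)+1,\qquad|\hat\mu(\gamma)-k|\le n.$$

### 1.3 Infinite cyclic fundamental group

In this subsection $M$ is oriented, $n\ge2$ and $\pi_1(M)=\mathbb Z$. Let $X$ be the universal covering, let $t$ be the generator of the deck group and put $M_m:=X/\langle t^m\rangle$. The components $\Lambda_wM$ are indexed by the *winding number* $w\in\mathbb Z$. The same holds for $M_m$, and $\Lambda_wM_m$ projects into $\Lambda_{wm}M$.

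**Definition 2 (Novikov numbers).** Denote by $\beta_r$ the rank of the finitely generated $\mathbb Q[t^{\pm1}]$-module $H_r(X;\mathbb Q)$, cf [Mi68], [N81].

Thus $\beta_r=0$ iff $H_r(X;\mathbb Q)$ is finite dimensional. Note that $\beta_0=\beta_1=0$.

**Theorem 1.** *Suppose some Novikov number is nonzero, and let $r\ge2$ be the least index with $\beta_r\ne0$. There exist constants $C$ and $D$ such that, for all integers $m,j$ with $1\le j\le m-D$, the group*
$$H_{j(r-1)}(\Lambda_1M_m;\mathbb Q)$$
*contains a nonzero class of level at most $Cm$.*

**Theorem 2.** *Suppose all Novikov numbers vanish. There exist a prime $q$, integers $d,m_0,a\ge1$ and $k_0\ge0$, and a constant $C$ such that, for all $i,j\ge1$, the group*
$$H_{k_0+aj}(\Lambda_{im_0}M_d;\mathbb F_q)$$
*contains a nonzero class of level at most $C(i+j)$.*

**Remark.** Theorem 2 is false with rational coefficients. Let $M$ be the mapping torus of the diffeomorphism $(u,v)\mapsto(u^2v,uv)$ of $S^3\times S^3$. For $m\ne0$ the map $t^m-1$ is bijective on $\pi_*(X)\otimes\mathbb Q$. The homotopy sequence of the evaluation fibration shows that $\Lambda_mM$ has the rational homology of a circle.

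### 1.4 Counting closed orbits

**Theorem 3.** *Let $M$ be oriented, $n\ge2$ and $\pi_1(M)=\mathbb Z$. For every $\Sigma$ there exist an integer $m_*\ge1$ and a constant $C$ with the following property. For each positive multiple $m$ of $m_*$, the mean index takes at least $m/(6n+3)$ different values on the closed orbits of winding number $m$ and period at most $Cm$.*

**Theorem 4.** *Let $M$ be a closed connected manifold of dimension at least two. Suppose $\pi_1(M)$ is infinite and is virtually solvable, linear over some field, or acylindrically hyperbolic. Then (0.2) holds for every fiberwise star-shaped hypersurface $\Sigma\subset T^*M$. In particular it holds for the number of geometrically distinct closed geodesics of every Riemannian or Finsler metric on $M$.*

The essential case of Theorem 4 is that of a virtually cyclic group. The other cases follow by counting conjugacy classes.

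**Remark.** For oriented $M$ with $\pi_1(M)=\mathbb Z$ we prove (0.2) for a smaller quantity, namely the number of different pairs (winding number, mean index) of simple orbits with period at most $T$. For the standard product metric on $S^1\times S^{n-1}$, $n\ge3$, this number is $O(T^2)$. So for this quantity the exponent two is optimal.

We do not know whether $N(T)$ itself can be $O(T^2)$, or whether the logarithm in (0.2) can be removed. We also do not treat arbitrary fundamental groups with $b_1=1$. For these, infinitely many closed geodesics are obtained in [CM24] for generic metrics.

## 2. The proof of Proposition 1

We use the sandwich argument of Macarini and Schlenk [MS11]. If $b>0$ is not the period of a closed orbit on $\Sigma$, let $HF_*(bh)$ be the Floer homology over $K$, in the class $\alpha$, of a Hamiltonian on $T^*M$ which equals $bh$ plus a constant outside a compact set. The grading uses the frames of section 1.1, with the sign for which the Conley–Zehnder index corresponds to the Morse index. The coherent orientations are twisted by the second Stiefel–Whitney class, as in the corrigendum to [AS06] and in [Ab15]. We need three known facts.

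**Fact 1.** If $bh\le b'h'$ there is a continuation map $HF_*(bh)\to HF_*(b'h')$. These maps are compatible with composition.

**Fact 2.** If $b$ is not the length of a closed geodesic, then $HF_*(b|p|)\cong H_*(\Lambda_\alpha^{\le b}M;K)$. Under these isomorphisms the continuation maps correspond to the inclusions. See [V99], [AS06], [SW06], [Ab15], and [W06] for the version with finite slope.

**Fact 3.** Suppose all closed orbits on $\Sigma$ are non-degenerate. Since $\alpha$ is nontrivial, $HF_*(bh)$ is the homology of a complex with two generators for each closed orbit $\gamma$ in the class $\alpha$ with $T(\gamma)<b$, cf [CFHW96]. Their degrees differ from $\hat\mu(\gamma)$ by at most $n$, cf [SZ92].

Non-degeneracy is a generic condition. So there are homogeneous functions $h_\nu\to h$, converging smoothly, whose closed orbits are all non-degenerate. By (1.1) we may assume $|p|\le h_\nu\le\kappa|p|$ for some constant $\kappa$.

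The sets of periods have measure zero. Hence we can choose $b\in(\ell(x),\ell(x)+1)$ such that all the groups in
$$HF_k(b|p|)\longrightarrow HF_k(bh_\nu)\longrightarrow HF_k(\kappa b|p|)$$
are defined. By Facts 1 and 2 the composition is induced by the inclusion $\Lambda_\alpha^{\le b}M\subset\Lambda_\alpha^{\le\kappa b}M$. It is nonzero, because the nonzero class $x$ comes from $\Lambda_\alpha^{\le b}M$. Therefore $HF_k(bh_\nu)\ne0$.

By Fact 3, $h_\nu$ has a closed orbit $\gamma_\nu$ in the class $\alpha$ with $T(\gamma_\nu)<b$ and $|\hat\mu(\gamma_\nu)-k|\le n$. The periods are bounded away from zero since $\alpha$ is nontrivial. A subsequence converges smoothly to a closed orbit on $\Sigma$, and Observation 2 finishes the proof. ∎

## 3. The proof of Theorem 1

Fix $x_0\in X$ and denote by $\Omega X$ the space of $H^1$-loops based at $x_0$. Evaluation $\Omega X\times S^1\to X$ defines the homology suspension
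$$\sigma:H_{k-1}(\Omega X;K)\to H_k(X;K).$$
Since $X$ is simply connected, the Serre spectral sequence of the path fibration gives the following statements over any field.

**Observation 3.**

1. For $k\ge1$ the space $H_k(\Omega X)$ has a natural finite filtration whose quotients are subquotients of $H_p(X)\otimes H_{k+1-p}(\Omega X)$, $2\le p\le k+1$.
2. For $k\ge2$ the image of $\sigma$ in $H_k(X)$ consists of the transgressive classes. So the cokernel of $\sigma$ has a finite filtration whose quotients are subquotients of $H_{k-p}(X)\otimes H_{p-1}(\Omega X)$, $2\le p\le k-1$.

In the rest of this section the coefficients are rational and $R:=\mathbb Q[t^{\pm1}]$.

**Lemma 1.** *There exists $y\in H_{r-1}(\Omega X)$ such that $z:=\sigma(y)$ is not a torsion element of the $R$-module $H_r(X)$.*

*Proof.* The spaces $H_k(X)$, $k<r$, are finite dimensional. By Observation 3(1) and induction, so are the spaces $H_k(\Omega X)$, $k\le r-2$. By Observation 3(2) the image of $\sigma$ has finite codimension in $H_r(X)$. Hence it is infinite dimensional, while the torsion submodule is finite dimensional. ∎

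**Lemma 2.** *There exists an integer $D\ge0$ such that for $m>D$ the images $z_i\in H_r(M_m)$ of the classes $t^iz$, $0\le i<m-D$, are linearly independent.*

*Proof.* Lift a triangulation of $M$ to $X$. The chain complex $C_*$ of $X$ consists of finitely generated free $R$-modules, and $C_*/(t^m-1)C_*$ is the chain complex of $M_m$.

The class $z$ is a non-torsion element of $C_r/\partial C_{r+1}$. Since $R$ is a principal ideal domain, there is an $R$-linear map $f:C_r/\partial C_{r+1}\to R$ with $f(z)\ne0$. After multiplying $f$ by a power of $t$ we may assume that $f(z)$ is a polynomial. Let $D$ be its degree.

The map $f$ induces a linear map $H_r(M_m)\to R/(t^m-1)$ which sends $z_i$ to $t^if(z)$. For $0\le i<m-D$ these are polynomials of different degrees, all smaller than $m$. So they are independent modulo $t^m-1$. ∎

*Proof of Theorem 1.* Let $1\le j\le m-D$. Choose a smooth path $c$ from $x_0$ to $tx_0$. Define
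$$\Phi:(\Omega X)^j\to\Lambda_1M_m$$
by sending $(\omega_0,\dots,\omega_{j-1})$ to the projection of the path
$$\omega_0\cdot c\cdot(t\omega_1)\cdot(tc)\cdots(t^{m-1}\omega_{m-1})\cdot(t^{m-1}c).$$
Here $\omega_i$ is the constant loop for $i\ge j$, and each of the $2m$ pieces is traversed in time $1/2m$. Put
$$x:=\Phi_*(y\times\cdots\times y)\in H_{j(r-1)}(\Lambda_1M_m).$$

A cycle representing $y$ has compact support. So there is a number $B$, independent of $j$ and $m$, which bounds $\|c\|$ and bounds $\|\omega\|$ on this support. Since $t$ is an isometry, $\ell(x)\le2Bm$.

It remains to show that $x\ne0$. By Lemma 2 there are classes $\xi_0,\dots,\xi_{j-1}\in H^r(M_m)$ with $\langle\xi_l,z_i\rangle=\delta_{li}$. Pull $\xi_l$ back by the evaluation map $\Lambda_1M_m\times S^1\to M_m$ and take the slant product with $[S^1]$. This gives classes $\hat\xi_l\in H^{r-1}(\Lambda_1M_m)$.

The map $(\Omega X)^j\times S^1\to M_m$ defined by $\Phi$ factors through a circle with $j$ copies of the reduced suspension of $\Omega X$ attached at different points. On the $i$-th copy it is evaluation, followed by $t^i$ and by the projection to $M_m$. Since $r\ge2$, the $r$-th cohomology of this space is the direct sum of those of the $j$ suspensions. Therefore
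$$\Phi^*\hat\xi_l=\sum_{i=0}^{j-1}\operatorname{pr}_i^*\eta_{li},\qquad \eta_{li}\in H^{r-1}(\Omega X),\qquad\langle\eta_{li},y\rangle=\pm\langle\xi_l,z_i\rangle=\pm\delta_{li}.$$

Expand the product of these $j$ classes and evaluate it on $y\times\cdots\times y$. As $r-1>0$, a term can contribute only if it has exactly one factor from each copy of $\Omega X$. Among those terms only $\prod_l\operatorname{pr}_l^*\eta_{ll}$ has nonzero value. So
$$\langle\hat\xi_0\cup\cdots\cup\hat\xi_{j-1},x\rangle=\pm1.\qquad∎$$

## 4. The proof of Theorem 2

Throughout this section $H_*(X;\mathbb Q)$ is finite dimensional.

### 4.1 The choice of the prime

The groups $H_*(X;\mathbb Z)$ need not be finitely generated. The next lemma avoids this difficulty.

**Lemma 3.** *There exist a prime $q$, a finite simply connected CW complex $F$ and a map $F\to X$ which induces isomorphisms in homology with coefficients in $\mathbb Q$ and in $\mathbb F_q$. Moreover $\tilde H_*(F;\mathbb Q)\ne0$.*

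*Proof.* A simply connected space receives a rational homology equivalence from a simply connected CW complex with one cell for each element of a basis of its rational homology, cf [FHT01], section 9. This gives $F\to X$ with $F$ finite.

The $\mathbb Z[t^{\pm1}]$-module $H_*(X;\mathbb Z)$ is finitely generated and torsion. So it is annihilated by a polynomial $P\in\mathbb Z[t]$ with $P(0)\ne0$. Let $E$ be the product of $P(0)$ and the leading coefficient of $P$. Then $H_*(X;\mathbb Z[1/E])$ is finitely generated over $\mathbb Z[1/E]$.

The relative homology $H_*(X,F;\mathbb Z[1/E])$ is thus finitely generated over $\mathbb Z[1/E]$ and rationally trivial, hence finite. Any prime $q$ which divides neither its order nor $E$ has the required property.

If $\tilde H_*(X;\mathbb Q)$ were zero, $M$ would have the rational homology of a circle. This is impossible for a closed oriented manifold of dimension at least two. ∎

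The vector space $H_*(X;\mathbb F_q)$ is finite. Choose $d\ge1$ such that $t^d$ acts on it as the identity. For the rest of section 4 we replace $M$ by $M_d$ and $t$ by $t^d$.

### 4.2 Contractible loops

The following lemma is due to Sullivan, cf [VS76]. We recall its short proof.

**Lemma 4.** *There exist integers $k_0\ge0$ and $a\ge1$ such that $H_{k_0+aj}(\Lambda F;\mathbb Q)\ne0$ for all $j\ge1$, where $\Lambda F$ is the free loop space of $F$.*

*Proof.* Order the generators of the minimal model of $F$ by degree. One of them has odd degree, for otherwise the cohomology would be a polynomial algebra, hence trivial or infinite dimensional. Let $v$ be the first odd generator and let $u_1,\dots,u_s$ be the preceding ones. Then $du_i=0$ and $dv=Q(u_1,\dots,u_s)$ for some polynomial $Q$.

The model of $\Lambda F$ in [VS76] has an additional generator $\bar g$ of degree $|g|-1$ for each generator $g$. Its differential is $d\bar g=-S(dg)$, where $S$ is the derivation with $Sg=\bar g$ and $S\bar g=0$. In particular
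$$d\bar u_i=0,\qquad d\bar v=-\sum_i\frac{\partial Q}{\partial u_i}\,\bar u_i.$$
The $\bar u_i$ are odd and $\bar v$ is even. So $\bar u_1\cdots\bar u_s\,\bar v^j$ is a nonzero cocycle. It is not exact, because by minimality all exact elements lie in the ideal generated by the generators without a bar. Take $k_0=\sum_i(|u_i|-1)$ and $a=|v|-1$. ∎

We also use a theorem of Gromov [G78]: *for a closed simply connected Riemannian manifold $V$ there is a constant $C$ such that every map of a finite $k$-dimensional complex into $\Lambda V$, $k\ge1$, is homotopic to a map into $\Lambda^{\le Ck}V$.*

**Proposition 2.** *There exist a constant $C$ and nonzero classes $x_j\in H_{k_0+aj}(\Lambda_0M;\mathbb F_q)$, $j\ge1$, with $\ell(x_j)\le Cj$.*

*Proof.* The coefficients in this proof are $\mathbb F_q$. Put $k=k_0+aj$.

The map $F\to X$ is a homology equivalence between simply connected spaces. By the comparison theorem for spectral sequences it induces homology equivalences of the based loop spaces, and hence of the free loop spaces. The integral homology of $\Lambda F$ is finitely generated in each degree. So Lemma 4 gives $H_k(\Lambda X)\cong H_k(\Lambda F)\ne0$.

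Let $V$ be the double of a smooth regular neighborhood of a polyhedron homotopy equivalent to $F$, in a Euclidean space of large dimension. It is closed and simply connected, and $F$ is a retract of $V$ up to homotopy. Choose a smooth map in the homotopy class of $V\to F\to X$. It is Lipschitz and induces a surjection $H_k(\Lambda V)\to H_k(\Lambda X)$. By Gromov's theorem every class in $H_k(\Lambda X)$ has level at most $Cj$, with $C$ independent of $j$.

It remains to find a class with nonzero image in $H_k(\Lambda_0M)$. The projection $\Lambda X\to\Lambda_0M$ is an infinite cyclic covering. So the sequence
$$H_k(\Lambda X)\xrightarrow{\ t-1\ }H_k(\Lambda X)\longrightarrow H_k(\Lambda_0M)$$
is exact, cf [Mi68].

The map $t$ is homotopic to a based map, and it acts trivially on $H_*(X)$. By Observation 3(1) and induction, the based map acts unipotently on each $H_l(\Omega X)$. The spectral sequence of $\Omega X\to\Lambda X\to X$ then shows that $t$ acts unipotently on $H_k(\Lambda X)$. A nilpotent endomorphism of a nonzero vector space is not onto. Hence the second map in the sequence is nonzero. ∎

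### 4.3 An invertible class

The loop product of Chas and Sullivan [CS99] is an associative product
$$*:H_k(\Lambda_wM;\mathbb F_q)\otimes H_l(\Lambda_{w'}M;\mathbb F_q)\to H_{k+l-n}(\Lambda_{w+w'}M;\mathbb F_q).$$
We need two of its properties.

**Fact 4.** One has $\ell(x*y)\le\ell(x)+\ell(y)$, cf [GH09], section 5. The argument given there applies to any coefficient field, since $M$ is oriented.

**Fact 5.** Let $\mathcal H$ be the local system on $M$ whose fiber at $p$ is the Pontryagin algebra $H_*(\Omega_pM;\mathbb F_q)$. By Poincaré duality the Serre spectral sequence of $\Lambda M\to M$ takes the form
$$E^2_{-p,s}=H^p(M;\mathcal H_s)\ \Longrightarrow\ H_{n-p+s}(\Lambda M;\mathbb F_q),\qquad0\le p\le n.$$
It is a spectral sequence of algebras converging to the loop product. The product on $E^2$ is the cup product combined with the Pontryagin product. This is due to Cohen, Jones and Yan [CJY04], and to Meier [Me11] for manifolds which are not simply connected.

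The spectral sequence splits according to the winding number. The generator of $\pi_1(M)$ defines a section of $\mathcal H_0$, hence an invertible element $\tau\in E^2_{0,0}$ of winding number one.

**Lemma 5.** *Some positive power of $\tau$ is central in $E^2$.*

*Proof.* Put $R:=\mathbb F_q[t^{\pm1}]$ and let $C_*$ be the simplicial chain complex of $X$ over $\mathbb F_q$. By the Smith normal form, $C_*$ is a finite direct sum of shifted complexes of the types $R$ and $R\xrightarrow{f_i}R$, with $f_i\ne0$. The first type does not occur, since the homology of $C_*$ is finite.

The ring $R/(\prod_if_i)$ is finite and $t$ is invertible in it. So there exists $m_1\ge1$ such that every $f_i$ divides $t^{m_1}-1$. Multiplication by $t^{m_1}-1$ on $C_*$ is then null-homotopic through an $R$-linear homotopy. On the $i$-th summand this homotopy is multiplication by $(t^{m_1}-1)/f_i$. Consequently $t^{m_1}$ acts as the identity on
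$$H^*(M;A)=H^*\big(\operatorname{Hom}_R(C_*,A)\big)$$
for every $R$-module $A$.

The monodromy of $\mathcal H$ along a loop is conjugation by that loop. So, if $A$ is the fiber of $\mathcal H$, the action of $t$ on $H^*(M;A)=E^2$ is conjugation by $\tau$ or by $\tau^{-1}$, depending on conventions. In either case $\tau^{m_1}$ is central. ∎

**Proposition 3.** *There exist $m_0\ge1$ and $e\in H_n(\Lambda_{m_0}M;\mathbb F_q)$ such that the map $x\mapsto e*x$ is bijective on $H_*(\Lambda M;\mathbb F_q)$.*

*Proof.* Suppose $u\in E^\nu_{0,0}$ is central and invertible in $E^\nu$. Since $d^\nu$ is a derivation and the characteristic is $q$, we have
$$d^\nu(u^q)=q\,u^{q-1}d^\nu u=0.$$
The same holds for $u^{-q}$. So $u^q$ represents a central and invertible element of $E^{\nu+1}$.

Start with $u=\tau^{m_1}$, given by Lemma 5, and note that $E^{n+1}=E^\infty$. With $m_0:=m_1q^{n-1}$ the element $\tau^{m_0}$ survives to an invertible element of $E^\infty$. Let $e\in H_n(\Lambda_{m_0}M;\mathbb F_q)$ represent it.

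Multiplication by $e$ preserves the filtration of $H_*(\Lambda M;\mathbb F_q)$ and is bijective on the associated graded space. The filtration has finite length, so multiplication by $e$ is bijective. ∎

*Proof of Theorem 2.* With $x_j$ as in Proposition 2 and $e$ as in Proposition 3, the class
$$e^{*i}*x_j\in H_{k_0+aj}(\Lambda_{im_0}M;\mathbb F_q)$$
is nonzero. By Fact 4 its level is at most $i\,\ell(e)+Cj$. Since $M$ stands for $M_d$, this is the assertion. ∎

## 5. The proof of Theorems 3 and 4

### 5.1 Orbits with a given winding number

*Proof of Theorem 3.* If some Novikov number is nonzero, put $m_*:=2D+2$ and $k_j:=j(r-1)$, in the notation of Theorem 1. Otherwise put $m_*:=2dm_0$ and $k_j:=k_0+aj$, in the notation of Theorem 2.

Let $m$ be a positive multiple of $m_*$ and let $1\le j\le m/2$. In the first case Theorem 1 gives a nonzero class of degree $k_j$ on $\Lambda_1M_m$. In the second case Theorem 2, with $i=m/(dm_0)$, gives one on $\Lambda_{m/d}M_d$. In both cases its level is bounded by a constant times $m$.

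Apply Proposition 1 on the covering and project the orbit to $\Sigma$. By Observation 2 we obtain a closed orbit $\gamma_{m,j}$ of winding number $m$ with
$$T(\gamma_{m,j})\le Cm,\qquad|\hat\mu(\gamma_{m,j})-k_j|\le n,$$
where $C$ does not depend on $m$ and $j$.

If $|j-j'|\ge2n+1$, then $\gamma_{m,j}$ and $\gamma_{m,j'}$ have different mean indices. Since $\lfloor m/2\rfloor\ge m/3$, there are at least $m/(6n+3)$ different values. ∎

### 5.2 Discarding the iterates

We prove (0.2) when $\pi_1(M)$ is infinite and virtually cyclic. By Observation 1 we may assume that $M$ is oriented and $\pi_1(M)=\mathbb Z$. Let $m_*$ and $C$ be given by Theorem 3, and put $c:=1/(6n+3)$.

For $w\ge1$ let $s(w)$ be the number of values of the mean index on the simple orbits of winding number $w$ and period at most $Cw$. Put $S(x):=\sum_{w\le x}s(w)$. Then
$$N(Cx)\ge S(x).\tag{5.1}$$
If some $s(w)$ is infinite there is nothing to prove. So we suppose that all of them are finite.

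Let $\gamma=\delta^i$, with $\delta$ simple, have winding number $m>0$ and period at most $Cm$. Then $\delta$ has winding number $w=m/i$ and period at most $Cw$, and $\hat\mu(\gamma)=(m/w)\hat\mu(\delta)$. Theorem 3 therefore gives
$$\sum_{w\mid m}s(w)\ge cm\qquad\text{for all positive multiples }m\text{ of }m_*.\tag{5.2}$$

Take $m=m_*p$ with $p>m_*$ prime. The divisors of $m$ are the numbers $w$ and $pw$ with $w\mid m_*$. So
$$\sum_{w\mid m_*}s(pw)\ge cp-S(m_*).$$
The numbers $pw$ which occur here are pairwise different as $p$ and $w$ vary. Sum over the primes in $(x/2,x]$. By the prime number theorem there is a constant $c'>0$ such that
$$S(m_*x)\ge c'\,\frac{x^2}{\log x}$$
for large $x$. Together with (5.1) this proves the first inequality in (0.2).

Next, sum (5.2) over all multiples $m\le x$ of $m_*$. Each $w$ divides at most $x/w$ of them. So there is a constant $c''>0$ such that
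$$\sum_{w\le x}\frac{s(w)}{w}\ge c''x$$
for large $x$. If $S(x)$ were $o(x^2)$, partial summation would show that the left side is $o(x)$. Hence $\limsup S(x)/x^2>0$, and the second inequality in (0.2) follows from (5.1).

### 5.3 The remaining groups

*Proof of Theorem 4.* Each of the three classes of groups is closed under passage to subgroups of finite index. By Observation 1 we may assume that $M$ is oriented. By section 5.2 we may assume that $\Gamma:=\pi_1(M)$ is not virtually cyclic.

Fix a finite generating set of $\Gamma$ and apply Proposition 1 with $k=0$. It shows that a nontrivial conjugacy class which contains a word of length at most $x$ is represented by a closed orbit of period at most $Cx$.

Suppose first that $\Gamma$ is virtually nilpotent. A finitely generated nilpotent group whose abelianization has rank at most one is virtually cyclic. So, after passing to a finite covering, there is a surjection $\Gamma\to\mathbb Z^2$. For large $x$ the words of length at most $x$ map onto at least $cx^2$ primitive vectors, with $c>0$. The corresponding closed orbits are simple and pairwise different. Hence $N(Cx)\ge cx^2$.

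Suppose now that $\Gamma$ is not virtually nilpotent. Then there is $\varepsilon>0$ such that, for large $x$, the words of length at most $x$ represent at least $e^{\varepsilon x}$ nontrivial conjugacy classes. This is proved in [BC10] for virtually solvable groups, in [BCLM13] for linear groups and in [HO13] for acylindrically hyperbolic groups.

All periods on $\Sigma$ are bounded below by some $T_0>0$. So a simple orbit has at most $Cx/T_0$ iterates of period at most $Cx$. Hence
$$N(Cx)\ge\frac{T_0}{Cx}\,e^{\varepsilon x},$$
and (0.2) holds in this case too. ∎
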